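# Optimal concentration for log-concave measures, up to a logarithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every centered log-concave random vector $X$ in $\mathbb R^n$ satisfies
$$\|f(X)-\mathbb Ef(X)\|_p\le C\log(en)\,\|\langle\nabla f(X),\tilde X\rangle\|_p\qquad(p\ge1),$$
where $\tilde X$ is an independent copy of $X$. Consequently, the infimum convolution conjecture of Latała and Wojtaszczyk holds up to a factor $C\log(en)$. Previous general bounds were polynomial in $n$. We also obtain a modified log-Sobolev inequality and Sudakov minoration for all log-concave measures, with the same loss.

## 1. Introduction

Throughout, $\mu$ is a centered log-concave probability measure with a density on $\mathbb R^n$, the vectors $X,\tilde X\sim\mu$ are independent, and $\ell=\log(en)$. The letters $C,c$ denote positive universal constants, and $B$ is the Euclidean unit ball. Put
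$$h_p(u)=\|\langle u,X\rangle\|_p,\qquad \Lambda(u)=\max_{\pm}\log\mathbb Ee^{\pm\langle u,X\rangle}.$$
The norm $h_p$ is the support function of the centroid body $Z_p$. For symmetric $\mu$, the Legendre transform $\Lambda^*$ is the Cramér transform.

Adamczak, Bednorz and Wolff [1] showed that modified log-Sobolev inequalities imply estimates $\|f-\mathbb Ef\|_p\le C\|N_p(\nabla f)\|_p$ for certain non-Euclidean norms $N_p$. Which norms does a given measure admit? Linear functions show that nothing smaller than $h_p$ is possible. For log-concave measures, linear functions are expected to be the only obstruction to concentration.

The standard form of this expectation is the conjecture of Latała and Wojtaszczyk [16]. It says that, with a universal $\beta$, every symmetric log-concave $\mu$ satisfies
$$\int e^{f\square\varphi}\,d\mu\int e^{-f}\,d\mu\le1,\qquad \varphi=\Lambda^*(\cdot/\beta),\tag{IC}$$
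for all bounded Borel $f$. Here $f\square\varphi(x)=\inf_y[f(y)+\varphi(x-y)]$. No convex cost larger than $\Lambda^*$ can work.

### Previous results

The conjecture is known for special classes, including product measures and uniform measures on $\ell_r^n$ balls [16]. In general, Latała and Nayar [15] obtained $\beta\le Cn^{5/12}$. Later isoperimetric estimates lower the exponent in their argument, but I know of no earlier subpolynomial bound.

Three consequences of the conjecture were proved in 2026 with universal constants:

- the Kannan–Lovász–Simonovits (KLS) conjecture, by Song–Zhang, Bizeul–Klartag–Lehec [6] and Balasubramanian–Kasiviswanathan [3];
- the log-Sobolev inequality for subgaussian log-concave measures [20];
- Zhang's comparison of weak and strong moments of norms [21].

The first two concern Euclidean gradients, and the third concerns norms. The related Sudakov minoration conjecture [14] was recently proved for unconditional measures [4].

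### New results

**Theorem 1.** For every $p\ge1$ and every integrable locally Lipschitz $f$,
$$\|f(X)-\mathbb Ef(X)\|_p\le C\ell\,\|\langle\nabla f(X),\tilde X\rangle\|_p .$$
If $\mu$ is isotropic, then also
$$\|f(X)-\mathbb Ef(X)\|_p\le C\|\langle\nabla f(X),\tilde X\rangle\|_p+C\sqrt{p\ell}\,\big\||\nabla f(X)|\big\|_p .$$

**Theorem 2.** The following hold with $\beta=C\ell$.

(a) If $\mu(A)\ge1/2$ and $p\ge1$, then $1-\mu(A+\beta Z_p)\le e^{-p}(1-\mu(A))$.

(b) The inequality (IC) holds.

(c) For every positive, bounded, locally Lipschitz $g$,
$$\operatorname{Ent}_\mu g\le\int\Lambda(\beta\nabla g/g)\,g\,d\mu .$$

**Theorem 3.** Let $p\ge1$.

(a) If $\mu$ is isotropic, then $Z_p$ is covered by $e^{Cp}$ Euclidean balls of radius $C\sqrt{p\ell}$.

(b) If $T\subset\mathbb R^n$ is finite, $|T|\ge e^p$, and $h_p(t-t')\ge a$ for all distinct $t,t'\in T$, then
$$\mathbb E\max_{t,t'\in T}\langle t-t',X\rangle\ge ca/\ell.$$

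No symmetry is assumed. I do not remove the factor $\ell$, so the conjectures with universal constants are not settled here.

### Method

We transport $\mu$ to a measure $\nu\le e^q\mu$ together with two successive noisy observations of $X$. Up to a small Euclidean error, the displacement is a function of the noisier observation. Given the less noisy observation, the displacement lies in a set of nearly flat directions of a convex potential, and this set has small metric entropy.

An information inequality then shows that the displacement can be approximately described by $O(q)$ bits, with no observation given. Conditionally on this description, only barycenters need to be estimated, and barycenters are controlled by linear functionals.

The statements that do not assume isotropy are linearly invariant. **From now on $\mu$ is isotropic.**

## 2. Tools

**Log-concavity.** Borell's lemma gives, for every real log-concave variable $\xi$,
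$$\|\xi\|_q\le C(q/p)\|\xi\|_p\qquad(1\le p\le q).\tag{1}$$
We use one recent result. For every isotropic log-concave $X$ and symmetric matrix $M$,
$$\operatorname{Var}\langle MX,X\rangle\le C\|M\|_{HS}^2.$$
This is due to Letwin [17], and it is also a special case of the KLS theorem [3, 6]. By Cauchy–Schwarz it implies
$$\|\mathbb E\langle X,u\rangle X\otimes X\|_{HS}\le C|u|.\tag{2}$$

**Entropy.** We write $H(\rho|\pi)$ for relative entropy, $I$ for mutual information and $\mathcal L$ for a law. We use the chain rule, data processing, Fano's inequality, and
$$\int g\,d\rho\le H(\rho|\pi)+\log\int e^g\,d\pi,\tag{3}$$
$$\mathbb E\,H(\mathcal L(U|O)\,|\,\pi)=I(U;O)+H(\mathcal L(U)\,|\,\pi).\tag{4}$$
If $\int e^{\langle u,x\rangle}d\pi\le e^{v|u|^2/2}$ for all $u$, then (3) gives
$$\Big|\int x\,d\rho\Big|^2\le2v\,H(\rho|\pi).\tag{5}$$
A $t$-uniformly log-concave $\pi$ satisfies the Bakry–Émery inequality
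$$H(\rho|\pi)\le\frac1{2t}\int\Big|\nabla\log\frac{d\rho}{d\pi}\Big|^2d\rho.\tag{6}$$
After centering, it also satisfies the hypothesis of (5) with $v=1/t$.

For square-integrable $U$ and an independent Brownian motion $W$, the I-MMSE formula [12] states
$$I(U;tU+W_t)=\frac12\int_0^t\mathbb E\big|U-\mathbb E[U\,|\,rU+W_r]\big|^2dr.\tag{7}$$
The integrand is nonincreasing in $r$.

**Transport.** Let $T$ be the Brenier map between densities $f_0,f_1$, let $U\sim f_0$, and let $0<r<1$. By McCann [19], the map $(1-r)\mathrm{id}+rT$ is injective, and $U_r=(1-r)U+rT(U)$ has a density $g_r$ with
$$g_r(U_r)\le f_0(U)^{1-r}f_1(T(U))^r\quad\text{a.s.}\tag{8}$$
This follows from the Monge–Ampère equation and the inequality $\det((1-r)\mathrm{Id}+rM)\ge(\det M)^r$ for $M\ge0$.

**Stochastic localization** [10, 13]. Let $\theta_t=tX+W_t$ and $\mu_t=\mathcal L(X|\theta_t)$. This measure is $t$-uniformly log-concave. Its mean $a_t$ and covariance $A_t$ satisfy
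$$da_t=A_t\,d\widetilde W_t,\qquad dA_t=\sum_k\Gamma_{k,t}\,d\widetilde W^k_t-A_t^2\,dt.$$
Here $\widetilde W$ is a Brownian motion in the filtration of $\theta$, and $\Gamma_{k,t}=\int(x-a_t)_k(x-a_t)^{\otimes2}d\mu_t$.

The following lemma is essentially known, from work of Eldan–Lehec [11], Bizeul–Klartag and Bizeul [5]. The letters $G,G_i$ always denote independent standard Gaussian vectors.

**Lemma 1.** There is $\tau=c/\ell$ with the following properties.

(a) $\mathbb P(\|A_t\|>2)\le(en)^{-4}$ for $t\le\tau$.

(b) $X=U+U'$, where $U,U'$ are functions of $(X,W)$, $\mathbb Ee^{\langle u,U\rangle}\le e^{C\ell|u|^2}$ for all $u$, and $\mathbb E|U'|^2\le1$.

(c) $\mathbb EN(G)\le C\sqrt\ell\,\mathbb EN(X)$ for every seminorm $N$.

*Proof.* Let $\sigma$ be the first time the spectrum of $A_t$ leaves $(1/2,2)$. Applying (2) to the isotropic image of $\mu_t$ gives $\|\sum_k\Gamma_{k,t}^2\|\le C\|A_t\|^3$.

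Let $M_t$ be the martingale part of $A_{t\wedge\sigma}$. The second derivative of $\operatorname{Tr}e^M$ in direction $\Gamma$ is at most $\operatorname{Tr}(e^M\Gamma^2)$. Hence $e^{-C\lambda^2t}\operatorname{Tr}e^{\lambda M_t}$ is a supermartingale for every real $\lambda$. If $\sigma\le\tau\le1/16$, then $\|M_\sigma\|\ge1/4$. Therefore
$$\mathbb P(\sigma\le\tau)\le2ne^{-c'/\tau}\le(en)^{-4}$$
for a suitable $\tau=c/\ell$. This proves (a).

For (b), take $U=a_{\sigma\wedge\tau}+(X-a_\tau)$. Conditioning on the process up to time $\tau$ gives
$$\mathbb Ee^{\langle u,U\rangle}\le e^{|u|^2/(2\tau)+2\tau|u|^2}.$$
Also $\mathbb E|a_\tau-a_{\sigma\wedge\tau}|^2\le\mathbb E[1_{\sigma<\tau}\operatorname{Tr}A_\sigma]\le2n(en)^{-4}\le1$.

For (c), the martingale $b_t=a_{t\wedge\sigma}+\widetilde W_t-\widetilde W_{t\wedge\sigma}$ has diffusion coefficient at least $\mathrm{Id}/2$. Apply Itô's formula to $\mathbb E_GN(b_t+\frac12\sqrt{\tau-t}\,G)$. The drift is nonnegative by convexity, so
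$$\tfrac12\sqrt\tau\,\mathbb EN(G)\le\mathbb EN(b_\tau)\le\mathbb EN(X)+\mathbb P(\sigma<\tau)\sqrt\tau\,\mathbb EN(G).$$
The last term can be absorbed on the left. ∎

## 3. Two information inequalities

**Lemma 2.** Let $P$ have a log-concave density on $\mathbb R^n$ with covariance at most $2\,\mathrm{Id}$. For every random variable $O$,
$$\mathbb E\big|\mathbb E[P|O]-\mathbb EP\big|^2\le C_1\ell\,(I(P;O)+1).$$

*Proof.* At the cost of a factor 2 we may assume that $P$ is isotropic. Write $P=U+U'$ as in Lemma 1(b), with $W$ independent of $(P,O)$. Then $I(U;O)\le I(P;O)$, so (5) gives $\mathbb E|\mathbb E[U|O]|^2\le C\ell\,I(P;O)$. Finally, $\mathbb E|\mathbb E[U'|O]|^2\le1$. ∎

Fix $s=C_0\ell$, where $C_0\ge1$ is a large universal constant. In particular we require $s\ge1/\tau$ and $s\ge600C_1\ell$. Put
$$Y_1=X+\sqrt s\,G_1,\qquad Y_2=Y_1+\sqrt s\,G_2 .$$

**Lemma 3.** Let $O=\phi(Y_2)+\sqrt s\,G_3$, where $\mathbb E|\phi(Y_2)|^2<\infty$. Then
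$$I(O;Y_2)\le C\big(I(O;Y_2\,|\,Y_1)+1\big).$$

*Proof.* The variables $X,Y_1,Y_2,O$ form a Markov chain, and $I(O;Y_2)<\infty$. Write $J=I(O;Y_2|Y_1)$. Let $k_1(o|y)$ and $k_0(o|x)$ be the densities of $O$ given $Y_1=y$ and given $X=x$. They are positive, and smooth in $y$ and $x$ respectively.

Differentiating the Gaussian kernel gives
$$\nabla_y\log k_1(o|y)=s^{-1}\mathbb E[Y_2-Y_1\,|\,O=o,Y_1=y].$$
By (5), $\mathbb E|\nabla_y\log k_1(O|Y_1)|^2\le2J/s$. Applying (6) to the Gaussian law of $Y_1$ given $X$ yields $I(O;Y_1|X)\le J$. Hence
$$I(O;Y_2|X)\le2J,\qquad \mathbb E|\nabla_x\log k_0(O|X)|^2\le2J/s.\tag{9}$$
The second bound follows from the first by the same differentiation, now with variance $2s$.

Take $\theta_t=tX+W_t$ with $W$ independent of everything else. Then
$$I(O;X)=I(O;\theta_t)+I(O;X|\theta_t).$$
By (6) for $\mu_t$ and by (9), the last term is at most $J/(st)$. By (7), with and without conditioning on $O$,
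$$I(O;\theta_t)=I(X;\theta_t)-I(X;\theta_t|O)=\frac12\int_0^t\mathbb E\big|\mathbb E[X|O,\theta_r]-a_r\big|^2dr .$$

Let $r\le\tau$. On the event $\|A_r\|\le2$, apply Lemma 2 to $\mu_r$. The complementary event contributes at most $\mathbb E[1_{\|A_r\|>2}|X|^2]\le C$, by Lemma 1(a) and $\mathbb E|X|^4\le Cn^2$. Since $I(O;X|\theta_r)\le I(O;X)$, the integrand is at most $C_1\ell(I(O;X)+1)+C$.

With $t=\min(\tau,1/(C_1\ell))$ we obtain
$$I(O;X)\le\tfrac12I(O;X)+C+CJ.$$
Conclude using $I(O;Y_2)=I(O;X)+I(O;Y_2|X)$ and (9). ∎

## 4. There are few flat directions

Let $e^{-V}$ and $e^{-\Phi}$ be the densities of $X$ and $Y_1$. The function $\Phi$ is smooth and convex. Define
$$D_y(v)=\Phi(y+v)-\Phi(y)-\langle\nabla\Phi(y),v\rangle,\qquad S_y(q)=\{v:D_y(v)\le q\}.$$
Let $m_y=\mathcal L(X|Y_1=y)$, with barycenter $b_y$. Since $dm_{y+v}/dm_y$ is proportional to $e^{\langle v,x\rangle/s}$, direct calculation gives
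$$H(m_y|m_{y+v})=\log\int e^{\langle v,x-b_y\rangle/s}dm_y=\frac{|v|^2}{2s}-D_y(v)\le\frac{|v|^2}{2s}.\tag{10}$$

Call $y$ *good* if $\operatorname{Cov}(m_y)\le2\,\mathrm{Id}$. By Lemma 1(a) with $t=1/s$, the point $Y_1$ is good with probability at least $1-(en)^{-4}$.

Moving $y$ in a nearly flat direction almost translates $m_y$.

**Lemma 4.** For all $y,v$ there is a coupling $P\sim m_y$, $Q\sim m_{y+v}$ with
$$\mathbb E|Q-P-v|^2\le2sD_y(v).$$

*Proof.* The density of $x-(y+rv)$ under $m_{y+rv}$ is
$$f_r(u)=(2\pi s)^{-n/2}\exp\big(\Phi(y+rv)-V(y+rv+u)-|u|^2/(2s)\big).$$
Let $T$ be the Brenier map from $f_0$ to $f_1$, and put
$$\delta_r=(1-r)\Phi(y)+r\Phi(y+v)-\Phi(y+rv).$$
By (8) and the convexity of $V$,
$$\log\frac{g_r(U_r)}{f_r(U_r)}\le\delta_r-\frac{r(1-r)}{2s}|T(U)-U|^2 .$$
The expectation of the left side is a relative entropy, so it is nonnegative. Divide by $r$ and let $r\to0$. Since $\delta_r/r\to D_y(v)$, we may take $P=y+U$ and $Q=y+v+T(U)$. ∎

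**Lemma 5.** If $y$ is good and $q\in\{1,2,4,\dots\}$, then $S_y(q)$ is covered by at most $e^{400q}$ balls of radius $8\sqrt{sq}$.

*Proof.* **A local bound.** Let $T\subset S_y(q)$ be finite, $8\sqrt{sq}$-separated, and contained in a ball of radius $16\sqrt{sq}$ with center $v_0$. We claim that $|T|\le e^{200q}$.

Let $L$ be uniform on $T$. Given $L$, draw $(P,Q)$ from Lemma 4 with $v=L$. Then $P\sim m_y$ is independent of $L$, and
$$Q=P+L+R,\qquad \mathbb E|R|^2\le2sq.$$
By (4) and (10),
$$I(L;Q)\le\mathbb EH(m_{y+L}|m_{y+v_0})\le128q.$$

Draw $L'$ from $\mathcal L(L|Q)$, conditionally independently of $(L,P)$ given $Q$. (Resampling of a label is also a key step in [21].) The triples $(L,L',Q)$ and $(L',L,Q)$ have the same law, so $\mathbb E\langle Q-b_y,L-L'\rangle=0$. Hence
$$\tfrac12\mathbb E|L-L'|^2=\mathbb E\langle L,L-L'\rangle=-\mathbb E\langle P-b_y+R,\,L-L'\rangle .$$
By independence and data processing,
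$$I(P;(L,L'))=I(P;L'|L)\le I((P,L);L')\le I(Q;L')\le128q.$$
Lemma 2 with $O=(L,L')$ and Cauchy–Schwarz now give
$$\tfrac12\big(\mathbb E|L-L'|^2\big)^{1/2}\le\sqrt{129C_1\ell q}+\sqrt{2sq}\le2\sqrt{sq}.$$
By separation, $\mathbb P(L\ne L')\le1/4$. Fano's inequality gives $\frac34\log|T|\le128q+\log2$, which proves the claim.

**Induction on $q$.** Suppose $|v|=2\sqrt s$. Under $m_y$, the variable $\langle v,x-b_y\rangle/s$ has $L^2$ norm at most $\sqrt{8/s}$. By (1), its exponential moment is at most 2 when $C_0$ is large. So (10) gives $D_y(v)\ge2-\log2>1$. By convexity, $S_y(1)\subset2\sqrt s\,B$, which is the case $q=1$.

For $q\ge2$, convexity gives $S_y(q)\subset2S_y(q/2)$. By induction, $S_y(q)$ is covered by $e^{200q}$ balls of radius $16\sqrt{sq}$. In each ball choose a maximal $8\sqrt{sq}$-separated subset of $S_y(q)$, and apply the local bound. ∎

**Lemma 6.** Let $y$ be good, and let $(\Delta_1,\Delta_2)$ be random vectors independent of $G$. Then
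$$I(\Delta_2;\Delta_2+\sqrt s\,G)\le C\Big(1+\mathbb ED_y(\Delta_1)+\frac1s\mathbb E|\Delta_2-\Delta_1|^2\Big).$$

*Proof.* Let $T_j$ be the set of centers from Lemma 5 for $q=2^j$. Write $\gamma_v=N(v,s\,\mathrm{Id})$, and set
$$\pi=\sum_{j\ge0}\frac{2^{-j-1}}{|T_j|}\sum_{v\in T_j}\gamma_v.$$
Let $j\ge0$ be minimal with $D_y(\Delta_1)\le2^j$, and choose $v\in T_j$ within $8\sqrt{s2^j}$ of $\Delta_1$. Then
$$H(\gamma_{\Delta_2}|\pi)\le(j+1)\log2+400\cdot2^j+\frac{|\Delta_2-v|^2}{2s}.$$
Since $2^j\le1+2D_y(\Delta_1)$, taking expectations and using (4) finishes the proof. ∎

## 5. The coupling

Write $\|\cdot\|_{Z_q}$ for the norm with unit ball $Z_q$. It is dual to $h_q$.

**Proposition 7.** Let $q\ge1$ and let $\nu\le e^q\mu$ be a probability measure. There are $X\sim\mu$, $X'\sim\nu$ and a random variable $O$ such that, with
$$\eta=\mathbb E[X'-X\,|\,O],\qquad \zeta=X'-X-\eta,$$
the following hold.

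(i) $\mathcal L((1-r)X+rX')\le e^{rq}\mu$ for $0\le r\le1$.

(ii) $I(O;(X,X'))\le Cq$.

(iii) $\mathbb E|\zeta|^2\le C\ell q$ and $\mathbb E\|\eta\|_{Z_q}\le C$.

(iv) $\mathbb E\|X'-X\|_{Z_q}\le C\ell$.

*Proof.* **Step 1: a triangular transport.** Let $\pi$ be the law of $w=(Y_2,Y_1,X)$. Let $\pi'$ be the law obtained in the same way starting from $\nu$, so that $\pi'\le e^q\pi$.

Construct $w'=(Y_2',Y_1',X')\sim\pi'$ one block at a time, as in Knothe's construction. First, $Y_2'$ is the image of $Y_2$ under the Brenier map between the first marginals. Each later block is transported by the Brenier map from its $\pi$-conditional law, given the earlier blocks of $w$, to its $\pi'$-conditional law, given the earlier blocks of $w'$. These laws have densities and finite second moments, and the unique optimal maps can be taken measurable in the conditioning variables. Put
$$\Delta_2=Y_2'-Y_2,\qquad\Delta_1=Y_1'-Y_1,\qquad\Delta_0=X'-X .$$
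Note that $\Delta_2$ is a function of $Y_2$ alone.

Let $w_r=(1-r)w+rw'$ for $0<r<1$. By injectivity, any initial blocks of $w_r$ determine the corresponding blocks of $w$. We may therefore multiply the inequalities (8) for the successive conditional laws. Writing $e^{-\Psi}$ for the density of $\pi$, we get
$$\frac{d\mathcal L(w_r)}{d\pi}(w_r)\le e^{rq-\delta_r},\qquad \delta_r=(1-r)\Psi(w)+r\Psi(w')-\Psi(w_r).\tag{11}$$
Up to an additive constant,
$$\Psi(y_2,y_1,x)=V(x)+\frac{|y_1-x|^2+|y_2-y_1|^2}{2s}.$$
This is convex, so $\delta_r\ge0$, and (i) follows.

Taking expected logarithms in (11) gives $\mathbb E\delta_r\le rq$. Keep only the quadratic terms, divide by $r$, and let $r\to0$. This yields
$$\mathbb E|\Delta_1-\Delta_0|^2+\mathbb E|\Delta_2-\Delta_1|^2\le2sq.\tag{12}$$
The same argument applies to the first two blocks, whose potential is $\Phi(y_1)+|y_2-y_1|^2/(2s)$. With Fatou's lemma it gives
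$$\mathbb ED_{Y_1}(\Delta_1)\le q.\tag{13}$$
Remainder estimates of this kind go back to [7, 9].

**Step 2: the displacement carries little information.** Set $O=\Delta_2+\sqrt s\,G_3$. We bound
$$I(O;Y_2|Y_1)=I(O;\Delta_2|Y_1).$$
By Lemma 6, (12) and (13), the good values of $Y_1$ contribute at most $Cq$.

For any other value $y$, the Gaussian capacity bound gives at most
$$\frac n2\log\Big(1+\frac{\mathbb E[|\Delta_2|^2\,|\,Y_1=y]}{ns}\Big)\le\sqrt{\frac ns}\;\mathbb E[|\Delta_2|^2\,|\,Y_1=y]^{1/2}.$$
Since $\nu\le e^q\mu$, (1) gives $\mathbb E|X'|^2\le e\,\||X|^2\|_q\le Cnq^2$, and so $\mathbb E|\Delta_2|^2\le Cnsq^2$. By Cauchy–Schwarz, these values contribute at most $(en)^{-2}\cdot Cnq\le Cq$.

Lemma 3 now gives $I(O;Y_2)\le Cq$. The pair $(X,X')$ is a function of $w$, and $I(O;w)=I(O;Y_2)$. This proves (ii).

**Step 3: the two parts of the displacement.** By (7) and the monotonicity of its integrand,
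$$\mathbb E\big|\Delta_2-\mathbb E[\Delta_2|O]\big|^2\le2s\,I(O;\Delta_2)\le Csq.$$
Together with (12), this gives $\mathbb E|\zeta|^2\le\mathbb E|\Delta_0-\mathbb E[\Delta_2|O]|^2\le C\ell q$.

If $h_q(u)\le1$, expanding the exponential and using (1) gives $\mathbb Ee^{cq\langle u,X\rangle}\le e^{cq}+1$. By (3), every probability measure $\rho$ of finite relative entropy therefore satisfies
$$\Big\|\int x\,d\rho\Big\|_{Z_q}\le C\Big(1+\frac{H(\rho|\mu)}q\Big).$$
Apply this to $\mathcal L(X|O)$ and $\mathcal L(X'|O)$. By (4) and (ii), both have expected relative entropy at most $Cq$. This proves (iii).

**Step 4: removing the Euclidean error.** Suppose $T\subset\{h_q\le1\}$ is $\varepsilon$-separated and has $\lceil e^q\rceil$ points. Gaussian Sudakov minoration and Lemma 1(c) give
$$c\varepsilon\sqrt q\le\mathbb E\max_{u\in T}|\langle u,G\rangle|\le C\sqrt\ell\,\mathbb E\max_{u\in T}|\langle u,X\rangle|\le C\sqrt\ell\,|T|^{1/q}.$$
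So $\{h_q\le1\}$ contains a $C\sqrt{\ell/q}$-net $T$ with $|T|\le e^q$. It follows that
$$\|\zeta\|_{Z_q}\le\max_{u\in T}|\langle u,X'-X\rangle|+\|\eta\|_{Z_q}+C\sqrt{\ell/q}\,|\zeta| .$$
Since $\nu\le e^q\mu$, we have $\mathbb E\max_{u\in T}|\langle u,X'\rangle|\le(|T|e^q)^{1/q}\le e^2$, and likewise for $X$. Now (iv) follows from (iii). ∎

## 6. Proof of Theorem 1

Let $N_q$ denote either of the two families of norms
$$N_q=\ell h_q\qquad\text{or}\qquad N_q=h_q+\sqrt{\ell q}\,|\cdot| .$$
Both satisfy $N_p\le N_q\le C(q/p)N_p$ for $p\le q$. By Proposition 7 and Markov's inequality, the dual norm satisfies $N_q^*(X'-X)\le C$ with probability at least $3/4$.

Let $f$ be bounded and locally Lipschitz. For $k\ge1$ choose any $t_k$ with
$$\mu(f>t_k)\le2^{-k}\le\mu(f\ge t_k).$$
These numbers are nondecreasing, and $t_1$ is an arbitrary median.

Apply Proposition 7 to $\nu=\mu(\,\cdot\,|f\ge t_{k+1})$ with $q=(k+1)\log2$. The point $X_r=(1-r)X+rX'$ has law at most $2^{r(k+1)}\mu$. By Fubini, almost surely $f$ is differentiable at $X_r$ for almost every $r$.

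At $r_0=(k-1)/(k+1)$ we have $\mathbb P(f(X_{r_0})>t_k)\le1/2$. So with probability at least $1/4$, both $N_q^*(X'-X)\le C$ and $f(X_r)$ crosses $[t_k,t_{k+1}]$ during $[r_0,1]$. Integrating along these segments and using the density bound gives
$$t_{k+1}-t_k\le\frac{C2^k}{k}\int_{\{t_k<f<t_{k+1}\}}N_k(\nabla f)\,d\mu.\tag{14}$$
Using instead the whole interval $[0,1]$ and $\mathbb P(f(X)>t_1)\le1/2$, we get
$$t_{k+1}-t_1\le C\int_0^1\mathbb EN_k(\nabla f(X_r))\,dr\le C2^{(k+1)/p}\|N_k(\nabla f)\|_p.\tag{15}$$

Suppose $g\ge0$ is bounded and locally Lipschitz, with $\mu(g>0)\le2^{-j}$ for an integer $j\ge1$. Its quantiles can be chosen with $t_1=\dots=t_j=0$, and then $\int g\,d\mu\le\sum_{k\ge j}2^{-k}(t_{k+1}-t_k)$. Summing (14) and using $N_k/k\le CN_j/j$ gives
$$j\int g\,d\mu\le C\int N_j(\nabla g)\,d\mu.\tag{16}$$

Return to $f$ and take $j=\lceil p\rceil$. Applying (16) to $g=(f-t_j)_+^p$, and then Hölder's inequality, gives
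$$\|(f-t_j)_+\|_p\le C\|N_p(\nabla f)\|_p.$$
By (15) with $k=j$, the number $t_j-t_1$ obeys the same bound. Repeating the argument for $-f$, we obtain, for every median $m$,
$$\|f-m\|_p\le C\|N_p(\nabla f)\|_p.\tag{17}$$
Truncation removes the boundedness assumption. Replacing $m$ by the mean costs a factor 2. Finally, $\|h_p(\nabla f(X))\|_p=\|\langle\nabla f(X),\tilde X\rangle\|_p$. ∎

## 7. Proof of Theorem 2

We use $N_q=\ell h_q$. Let $F$ be the distribution function of the density $\frac12e^{-|x|}$. Both $\log F$ and $\log(1-F)$ are 1-Lipschitz.

Let $d_p$ be distance in the norm $\|\cdot\|_{Z_p}$, and write $A^{p,r}=\{d_p(\cdot,A)<r\}$. Take $\alpha=C\ell$ with $C$ large. We first show that $\mu(A)=F(x)$ implies
$$\mu(A^{t,2\alpha})\ge F(x+t)\quad(t\ge1),\qquad \mu(A^{1,\alpha t})\ge F(x+t)\quad(0<t\le1).\tag{18}$$

*Case $t\ge1$.* If a set $E$ has $\mu(E^{t,\alpha})\le1/2$, then (17) for $f=(1-d_t(\cdot,E)/\alpha)_+$ gives $\mu(E)\le e^{-t}\mu(E^{t,\alpha})$. Let $A'$ be the complement of $A^{t,2\alpha}$. The sets $A^{t,\alpha}$ and $(A')^{t,\alpha}$ are disjoint, so one of them has measure at most $1/2$.

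- If the first does, then $\mu(A^{t,\alpha})\ge e^tF(x)\ge F(x+t)$.
- If the second does, then $\mu(A')\le e^{-t}(1-F(x))\le1-F(x+t)$.

*Case $t\le1$.* Suppose $\mu(A^{1,\alpha t})=F(x+t')$ with $t'<t$. Put $\kappa=\min(F(x),1-F(x+t'))$. Apply (17) with $p=1$ to $\min(d_1(\cdot,A),\alpha t)$. Since $F'=\min(F,1-F)$,
$$\alpha t\kappa\le C\ell\,(F(x+t')-F(x))\le eC\ell\,t'\kappa.$$
This is impossible when $\alpha/\ell$ is large. So (18) holds, and **(a)** is its first part for $x\ge0$.

Next we record two elementary bounds:
$$h_p(u)\le C(p+\Lambda(u))\quad(p\ge1),\qquad t\,h_1(u)\le C(t^2+\Lambda(u))\quad(0\le t\le1).\tag{19}$$
The first follows from $\mathbb P(|\langle u,X\rangle|>\Lambda(u)+y)\le2e^{-y}$. The second follows from $\Lambda\ge\log\cosh h_1\ge c\min(h_1^2,h_1)$.

**(b)** We follow the reduction to the exponential measure in [16]. By Maurey [18], the density $\frac12e^{-|x|}$ satisfies the infimum convolution inequality with cost $\omega(t)=\min(t^2,|t|)/36$.

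Take $\beta$ to be a large multiple of $\alpha$. By (19) and convexity, $\varphi=\Lambda^*(\cdot/\beta)$ is at most $\omega(t)$ on $2\alpha Z_t$ for $t\ge1$, and on $\alpha tZ_1$ for $0<t\le1$.

Put $f^\sharp(x)=\inf\{a:\mu(f\le a)\ge F(x)\}$. Its law under $dF$ is the law of $f$ under $\mu$. Applying (18) to $\{f\le f^\sharp(x)\}$ gives
$$(f\square\varphi)^\sharp(x+t)\le f^\sharp(x)+\omega(t)$$
for $t>0$. For $t\le0$ this holds by monotonicity, since $f\square\varphi\le f$. Thus $(f\square\varphi)^\sharp\le f^\sharp\square\omega$, and Maurey's inequality gives (IC).

**(c)** Assume $\int g\,d\mu=1$. For a large constant $K$, put
$$\psi(x)=x\log x-x+1,\qquad \mathcal H=\int\psi(g)\,d\mu=\operatorname{Ent}_\mu g,\qquad \mathcal E=\int\Lambda(K\ell\nabla g/g)\,g\,d\mu.$$
For $j\ge1$ we have $\mu(g>2^j)\le2^{-j}$. Apply (16) to $\min((g-2^j)_+,2^j)$ and use (19):
$$j2^j\mu(g\ge2^{j+1})\le\frac CK\int_{\{2^j<g<2^{j+1}\}}\big(j+\Lambda(K\ell\nabla g/g)\big)g\,d\mu .$$
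On this set $jg\le C\psi(g)$. Summing over $j$ gives
$$\int_{\{g\ge4\}}\psi(g)\,d\mu\le\frac CK(\mathcal H+\mathcal E).$$

Let $m$ be a median of $\bar g=\min(g,4)$, and put $v=\int(\bar g-m)^2d\mu$. Apply (16) with $j=1$ to $(\bar g-m)_\pm^2$, and then (19) with $t=|\bar g-m|/4$. This gives $v\le\frac CK(v+\mathcal E)$, so $v\le C\mathcal E/K$ for large $K$.

Since $\psi(x)\le(x-1)^2$ and $\int(g-4)_+d\mu\le1$,
$$\int_{\{g<4\}}\psi(g)\,d\mu\le\int(\bar g-1)^2d\mu\le v+\Big(\int(g-4)_+d\mu\Big)^2\le v+C\int_{\{g\ge4\}}\psi(g)\,d\mu .$$
Altogether $\mathcal H\le\frac CK(\mathcal H+\mathcal E)$, so $\mathcal H\le\mathcal E$ for large $K$. ∎

## 8. Proof of Theorem 3

**(a)** By Jensen's inequality, we may replace $X$ by $(X-\tilde X)/\sqrt2$ and assume symmetry.

Call a closed symmetric convex set $K$ *admissible* if $\mu(K/2)\ge0.99$ and $K\supset C_2\sqrt{p\ell}\,B$, where $C_2$ is large. For such $K$, consider
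$$L=\{v:\mu(v+K)\ge e^{-C_3p}\}.$$
This set is convex by log-concavity. We claim that $\frac12Z_p\subset\overline{L+K}$ for a universal $C_3$.

Fix $u\ne0$ and let $A=\{x:\langle u,x\rangle\ge h_p(u)/2\}$. By Paley–Zygmund and (1), $\mu(A)\ge e^{-Cp}$. Apply Proposition 7 to $\mu(\cdot|A)$ with $q=Cp$. Then $X'-\eta=X+\zeta$ lies in $K$ with probability at least $0.98$.

By (ii), (4) and Markov's inequality, there is a value of $O$ for which $\rho=\mathcal L(X'|O)$ satisfies
$$\rho(A)=1,\qquad\rho(\eta+K)\ge1/2,\qquad H(\rho|\mu)\le Cp.$$
By (3), $\rho(E)\log(1/\mu(E))\le H(\rho|\mu)+\log2$ for every Borel set $E$. Hence $\eta\in L$ when $C_3$ is large, and $L+K$ meets $A$. Comparing support functions proves the claim.

A maximal disjoint family of sets $v+K$ with $v\in L$ has at most $e^{C_3p}$ members. Therefore $\frac12Z_p$ is covered by $e^{C_3p}$ translates of $3K$.

Now take any $\lfloor e^{C_3p}\rfloor+1$ distinct points $v_i\in Z_p$, and let
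$$K=\{x:|\langle x,v_i-v_j\rangle|\le C_4\sqrt{p\ell}\,|v_i-v_j|\ \text{ for all }i,j\}.$$
By Lemma 1(b) and a union bound, $K$ is admissible for large $C_4$. Two of the points $v_i/2$ lie in the same translate of $3K$, so $|v_i-v_j|\le12C_4\sqrt{p\ell}$ for some $i\ne j$. This packing bound proves (a).

**(b)** Let $M$ be the expected maximum, let $q\ge1$, and write $\mathcal N$ for covering numbers. Lemma 1(c) and Gaussian Sudakov minoration give
$$\mathcal N\big(T,\,CM\sqrt{\ell/q}\,B\big)\le e^q.$$
The duality theorem of Artstein, Milman and Szarek [2] states that $\log\mathcal N(B,CK^\circ)\le C\log\mathcal N(K,B)$ for symmetric convex bodies $K$. With (a), it gives
$$\mathcal N\big(B,\,C\sqrt{q\ell}\,Z_q^\circ\big)\le e^{Cq}.$$
Hence $\mathcal N(T,CM\ell Z_q^\circ)\le e^{C_5q}$, where we may take $C_5\ge1$.

If $p\ge2C_5$, take $q=p/(2C_5)$. Two distinct points of $T$ then satisfy $h_q(t-t')\le CM\ell$, and (1) gives $a\le CM\ell$. If $p<2C_5$, then (1) directly gives $a\le Ch_1(t-t')\le CM$. ∎

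## References

Standard facts on log-concave measures, including (1), can be found in [8].

1. R. Adamczak, W. Bednorz, P. Wolff, *Moment estimates implied by modified log-Sobolev inequalities*, arXiv preprint, 2015.
2. S. Artstein, V. Milman, S. Szarek, *Duality of metric entropy*, Ann. of Math. 159 (2004).
3. K. Balasubramanian, S. Kasiviswanathan, *A dimension-free bound on the Poincaré constant of isotropic log-concave measures*, arXiv:2610.07728.
4. W. Bednorz, R. Martynek, R. Meller, *Sudakov minoration for unconditional log-concave vectors*, arXiv:2609.31782.
5. P. Bizeul, *Optimal MM\* bounds for convex bodies*, arXiv:2607.29458.
6. P. Bizeul, B. Klartag, J. Lehec, *Presenting a proof of the Kannan–Lovász–Simonovits conjecture*, arXiv:2610.05474.
7. S. Bobkov, M. Ledoux, *From Brunn–Minkowski to Brascamp–Lieb and to logarithmic Sobolev inequalities*, Geom. Funct. Anal. 10 (2000).
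8. S. Brazitikos, A. Giannopoulos, P. Valettas, B.-H. Vritsiou, *Geometry of Isotropic Convex Bodies*, AMS, 2014.
9. D. Cordero-Erausquin, *Transport inequalities for log-concave measures, quantitative forms, and applications*, Canad. J. Math. 69 (2017).
10. R. Eldan, *Thin shell implies spectral gap up to polylog via a stochastic localization scheme*, Geom. Funct. Anal. 23 (2013).
11. R. Eldan, J. Lehec, *Bounding the norm of a log-concave vector via thin-shell estimates*, Lecture Notes in Math. 2116 (2014).
12. D. Guo, S. Shamai, S. Verdú, *Mutual information and minimum mean-square error in Gaussian channels*, IEEE Trans. Inform. Theory 51 (2005).
13. B. Klartag, J. Lehec, *Isoperimetric inequalities in high-dimensional convex sets*, lecture notes, 2024.
14. R. Latała, *Sudakov-type minoration for log-concave vectors*, Studia Math. 223 (2014).
15. R. Latała, P. Nayar, *Hadamard products and bounds on moments of random vectors*, Adv. Math. 375 (2020).
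16. R. Latała, J. O. Wojtaszczyk, *On the infimum convolution inequality*, Studia Math. 189 (2008).
17. B. Letwin, *The KLS constant is $O(\log^{1/4}n)$*, arXiv:2607.24164.
18. B. Maurey, *Some deviation inequalities*, Geom. Funct. Anal. 1 (1991).
19. R. McCann, *A convexity principle for interacting gases*, Adv. Math. 128 (1997).
20. OpenAI, *A dimension-free logarithmic Sobolev inequality for subgaussian log-concave measures*, preprint, 2026, github.com/openai/math.
21. H. Zhang, *Weak and strong moments of log-concave measures*, arXiv:2611.18867.
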